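\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\F}{\operatorname{F}}
\newcommand{\type}[1]{$\mathrm{(#1)}$}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{case}[theorem]{}

\begin{document}

\title{Conjugacy classes of birational involutions of $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

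\begin{abstract}
We classify birational involutions of rationally connected complex threefolds up to conjugacy, apart from two exceptional classes described by bounded data. No assumption is made on the fixed locus. There are four mutually exclusive normal forms. For each we give a complete conjugacy invariant and describe the involutions that belong to the Cremona group. We then prove a Torelli theorem for Cremona involutions fixing a surface of general type of large volume. In particular, a very general double plane of large degree is fixed by exactly one conjugacy class.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$ and write $\Cr_n$ for the group of birational selfmaps of $\PP^n$. The involutions of the plane were described by Bertini. The modern form of his result is as follows.

\begin{theorem}[\cite{BB}]
An involution in $\Cr_2$ is conjugate to a linear, de Jonqui\`eres, Geiser or Bertini involution. Its conjugacy class is determined by the non-rational part of its fixed curve.
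\end{theorem}

In dimension three, Prokhorov \cite{P} attached to an involution $\tau$ the non-uniruled divisorial component $\F(\tau)$ of its fixed locus, and found a list of models for the involutions with $\F(\tau)\ne\varnothing$. He left open when two members of the list are conjugate and which of them act on rational threefolds. Involutions with $\F(\tau)=\varnothing$ were not classified. Much of the later work concerns obstructions to conjugacy; see the survey \cite{KT}. Here we look for \emph{complete} invariants.

\begin{case}{\bf Conic structures.}\label{conic}
Let $\tau$ be a birational involution of a rationally connected threefold $Y$, and put $G=\{1,\tau\}$. A \emph{conic structure} is a $G$-stable subfield $\CC(u,v)\subset\CC(Y)$ over which $\CC(Y)$ is the function field of a conic. It can be written as
\[
x_0^2=\phi_1(u,v)x_1^2+\phi_2(u,v)x_2^2
\]
in one of the following two ways.
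\begin{itemize}
\item[$(+)$] $\tau$ acts by $x_0\mapsto -x_0$. We put $d=-\phi_1\phi_2$, taken modulo squares, and $\alpha=(\phi_1,\phi_2)\in\Br\CC(u,v)$.
\item[$(-)$] $\tau$ fixes the $x_i$ and acts on $(u,v)$ by an involution $\iota\in\Cr_2$ which preserves $\phi_1,\phi_2$. We put $\alpha=(\phi_1,\phi_2)\in\Br\bigl(\CC(u,v)^\iota\bigr)$.
\end{itemize}
Let $S$ be a normal projective $G$-model of $\CC(u,v)$. In case $(+)$ the \emph{discriminant} $\Delta\subset S$ is the union of the curves along which $d$ or $\alpha$ ramifies. In case $(-)$ it is the union of the curves, not fixed pointwise by $\iota$, along whose images in $S/\iota$ the class $\alpha$ ramifies.

For a $G$-invariant pencil $|R|$ of rational curves put $\delta(R)=\Delta\cdot R$, computed on any smooth model where the pencil has no base points. The pencil is \emph{small} if $\delta(R)\le5$.
\end{case}

\begin{definition}
The involution $\tau$ is \emph{exceptional} if either
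\begin{itemize}
\item[\type{F}] it is conjugate to an automorphism of a Fano threefold with canonical singularities, or
\item[\type{B}] it has a conic structure with two different small pencils.
\end{itemize}
\end{definition}

The involutions of class \type{F} form a bounded family by \cite{KMMT}. In class \type{B} the $G$-pairs $(S,\Delta)$ can be chosen in a bounded family, and each carries boundedly many conic structures (Corollary \ref{classB}). Our first result describes all other involutions.

\begin{theorem}\label{main}
Let $\tau$ be a non-exceptional birational involution of a rationally connected threefold $Y$.
\begin{enumerate}
\item $\tau$ is conjugate to a normal form of exactly one of the following four types:
\begin{itemize}
\item[\type{C^+}] a conic structure of kind $(+)$ without small pencils;
\item[\type{C^-}] a conic structure of kind $(-)$ without small pencils;
\item[\type{D^+}] an involution of a surface $V$ over $\CC(t)$;
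\item[\type{D^-}] the involution $t\mapsto-t$ of $V=V_0\otimes\CC(t)$, where $V_0$ is a surface over $\CC(t^2)$.
\end{itemize}
In the last two cases $V$ is either a del Pezzo surface with $\Pic(V)^G\simeq\ZZ$, or the generic fiber over the small pencil of a conic structure.

\item Two non-exceptional normal forms of the same type are conjugate if and only if:
\begin{center}
\begin{tabular}{l|p{280pt}}
\type{C^+}& an element of $\Cr_2$ takes $(d,\alpha)$ to $(d',\alpha')$\\
\type{C^-}& an element of $\Cr_2$ takes $(\iota,\alpha)$ to $(\iota',\alpha')$\\
\type{D^+}& after a M\"obius substitution in $t$, the surfaces $V$ and $V'$ are $G$-birational over $\CC(t)$\\
\type{D^-}& after a substitution $t\mapsto\lambda t^{\pm1}$, the surfaces $V_0$ and $V'_0$ are birational over $\CC(t^2)$
\end{tabular}
\end{center}

\item In types \type{C^\pm}, $Y$ is rational if and only if the image of $\alpha$ in $\Br\CC(u,v)$ satisfies \textup{(a)} or \textup{(b)} of Theorem \ref{CKPZ}. In types \type{D^\pm}, $Y$ is rational if and only if $V$ is birational over $\CC(t)$ to $\PP^2$ or to a member of a bounded set $\mathfrak W$, independent of $\tau$.
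\end{enumerate}
\end{theorem}

Thus all the invariants live on surfaces, whose birational maps are described in \cite{I96}. Proposition \ref{4K} gives a numerical test for being non-exceptional.

Our second result concerns the extent to which $\F(\tau)$ determines $\tau$. For a surface $F$, let $\mathcal T(F)$ be the set of conjugacy classes of involutions $\tau\in\Cr_3$ such that $\F(\tau)$ is birational to $F$.

\begin{theorem}\label{Torelli}
There is a constant $N$ with the following property. Let $F$ be a minimal surface of general type with $K_F^2>N$. Then every class in $\mathcal T(F)$ is non-exceptional, of type \type{C^+} or \type{D^+}. Moreover:
\begin{enumerate}
\item The classes of type \type{C^+} correspond bijectively to the $\Aut(F)$-orbits of pairs $(j,\alpha)$. Here $j$ is an involution of $F$ with rational quotient, and $\alpha\in\Br(\CC(F)^j)$ is split by $\CC(F)$ and satisfies \textup{(a)} or \textup{(b)} of Theorem \ref{CKPZ}.
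\item There are at most eight classes of type \type{D^+}. In particular, $\#\mathcal T(F)\le8$ if $F$ is not birational to a double plane.
\item If $F$ is the double plane branched over a very general curve $\{f(u,v)=0\}$ of even degree $b\ge20$, then $\mathcal T(F)$ consists of the single class of
\[
(u,v,x)\longmapsto\bigl(u,\,v,\,f(u,v)/x\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Rationality of the threefold is essential here. The surface in (iii) is fixed by uncountably many non-conjugate involutions of rationally connected threefolds (Remark \ref{many}).
\end{remark}

These results fall short of a full classification. We do not classify the exceptional involutions, among which is the linear one, and we do not compute $N$ or $\mathfrak W$.

The proofs use the Sarkisov program. The observation that links over a point are bounded is taken from Blanc, Lamy and Zimmermann \cite{BLZ}. The perturbation in Lemma \ref{two} follows the method of Hacon and McKernan \cite{HM}. Our statements on rationality rely on the recent proof of Shokurov's conjecture by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ}. Theorem \ref{Torelli}(iii) also uses an inequality of Chen \cite{Ch}.

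Section \ref{s2} collects known results. Section \ref{s3} studies discriminants. Parts (i) and (ii) of Theorem \ref{main} are proved in Section \ref{s4}, and part (iii) in Section \ref{s5}. Section \ref{s6} contains the proof of Theorem \ref{Torelli}.

\section{Preliminaries}\label{s2}

\begin{case}{\bf Notation.}
A set of varieties, possibly with divisors, maps or $G$-actions, is \emph{bounded} if all its members occur as fibers of one family of finite type. A set of surfaces over $\CC(t)$ is bounded if its members are the generic fibers of a bounded set of morphisms to $\PP^1$.

We sometimes forget the action, that is, take $G$ trivial. A conic structure is then given by a class $\alpha\in\Br\CC(u,v)$, and $\Delta$ is its ramification curve.
\end{case}

\begin{case}{\bf Sarkisov links.}\label{links}
A $G$-birational map between three-dimensional $G$-Mori fiber spaces is a composition of isomorphisms and links \cite{Co}, \cite{HM}; see \cite{P21} for the equivariant setting.

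A link from $X/Z$ to $X'/Z'$ takes place over a $G$-variety $T$, with contractions $Z\to T\leftarrow Z'$. It contains a sequence of maps over $T$,
\[
U_0\dashrightarrow U_1\dashrightarrow\dots\dashrightarrow U_r,
\]
which are isomorphisms in codimension one. The $U_i$ are terminal and $G\QQ$-factorial, with $\rho(U_i/T)^G=2$. If $Z\neq T$, then $U_0=X$. If $Z=T$, then $U_0\to X$ is an extremal divisorial contraction. The same holds for $U_r$ and $X'/Z'$.

The relative nef cones of the $U_i$ fill a two-dimensional cone. Its edges $H$ and $H'$ define the contractions of $U_0$ and $U_r$ at the two ends of the link. Both contractions are $K$-negative, so $-K$ is in the interior of this cone.

In particular, if $T$ is a point, then $-K_{U_k}$ is nef and big for some $k$. The anticanonical model of $U_k$ is a Fano threefold with canonical singularities on which $G$ acts biregularly.
\end{case}

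\begin{case}{\bf Surfaces over $\CC(t)$.}\label{surfaces}
A smooth projective geometrically rational surface $V$ over $\CC(t)$ has a dense set of rational points \cite[IV.6.10]{Ko}. We use the following facts from \cite{I96}.

A minimal $V$ is a del Pezzo surface with $\Pic(V)\simeq\ZZ$, or a conic bundle with $8-K_V^2$ singular geometric fibers. If $K_V^2\ge5$, then $V$ is rational. If $\Pic(V)\simeq\ZZ$ and $K_V^2=4$, then the blowup of a general point is a conic bundle with five singular fibers. If $\Pic(V)\simeq\ZZ$ and $K_V^2\le3$, then every minimal surface birational to $V$ is isomorphic to $V$, and $V$ is not birational to a conic bundle.
\end{case}

Every conic over $\CC(u,v)$ has a standard model over a blowup $S$ of $\PP^2$ \cite{Sa}. The discriminant of this model is the ramification curve of $\alpha$. It is nodal, and the residues of $\alpha$ define non-trivial double covers of its normalized components, branched only over the nodes.

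\begin{theorem}[\cite{CKPZ}]\label{CKPZ}
A standard conic bundle over a rational surface $S$ with $|2K_S+\Delta|\ne\varnothing$ is not rational. Consequently, the function field of a conic with class $\alpha\in\Br\CC(u,v)$ is rational over $\CC$ if and only if, for the ramification curve $\Delta$ of $\alpha$, one of the following holds:
\begin{itemize}
\item[\textup{(a)}] there is a pencil of rational curves with $\delta(R)\le3$;
\item[\textup{(b)}] on some model $\PP^2$ the curve $\Delta$ is a smooth quintic, and the theta characteristic defined by the residue is even.
\end{itemize}
\end{theorem}

The second assertion is Iskovskikh's form of Shokurov's conjecture. For the equivalence of the two forms see \cite{I87}, \cite{P18}.

\begin{theorem}[\cite{Ch}]\label{Chen}
Let $B\subset\PP^2$ be a very general curve of degree $b$. For every irreducible curve $C\ne B$, with normalization $\nu\colon C^\nu\to C$, one has
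\[
2g(C^\nu)-2+\#\nu^{-1}(B)\ge(b-4)\deg C.
\]
\end{theorem}

\section{Conic bundles}\label{s3}

\begin{lemma}\label{invariants}
Every conic structure has one of the forms in \textup{\ref{conic}}. Up to $G$-isomorphism over the base it is determined by $(d,\alpha)$, respectively by $(\iota,\alpha)$, and it determines these data.
\end{lemma}

\begin{proof}
Suppose that $G$ acts trivially on the base. It acts linearly on the anticanonical plane of the conic, with eigenspaces of dimensions $1$ and $2$. This gives an equation $x_0^2=q(x_1,x_2)$. Two such $G$-conics are isomorphic exactly when the binary forms $q$ are isometric. Binary forms are classified by $d$ and $\alpha$.

If $G$ acts faithfully on the base, then the conic descends to the invariant field. There it is determined by its Brauer class.
\end{proof}

\begin{lemma}\label{smooth}
Let $C\subset S$ be an irreducible curve. Suppose that the conic extends to a smooth $G$-equivariant family over the generic points of $G\cdot C$. Then $C\not\subset\Delta$.
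\end{lemma}

\begin{proof}
In case $(+)$ the involution is non-trivial on the special fiber. Otherwise it would act trivially on a tangent space of the total space. So the form $q$ is non-degenerate over the local ring of $C$, and both $d$ and $\alpha$ are unramified.

In case $(-)$ we may assume that $C$ is not fixed pointwise. Then $S\to S/\iota$ is \'etale at the generic point of $C$. The smooth family descends, so $\alpha$ is unramified.
\end{proof}

\begin{lemma}\label{two}
Let $G$ have order at most $2$, and let $c\in\{1/3,1/4\}$. Suppose that a conic structure has two different invariant pencils $|R|$, $|R'|$ of rational curves with $\delta(R),\delta(R')<2/c$. Then the base has a $G$-model $S$ on which $|R|$ is base point free, the pair $(S,c\Delta)$ is $(1-c)$-log canonical, and $-(K_S+c\Delta)$ is ample. The triples $(S,\Delta,|R|)$ so obtained, with their $G$-actions, are bounded.
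\end{lemma}

\begin{proof}
Choose a smooth $G$-model $Z$ on which both pencils are base point free and $\Delta$ has simple normal crossings. Put $D=K_Z+c\Delta$. Then $D\cdot R<0$ and $D\cdot R'<0$.

The components of the fibers of $|R|$ span the hyperplane $R^\perp\subset N^1(Z)$. They generate a rational polyhedral cone $\mathcal V\subset R^\perp$, and $R$ lies in its interior. Let $\mathcal A$ be the convex set of invariant ample $\QQ$-classes $A$ with $(D+A)\cdot R=0$.

Adding a large multiple of $R$ to an element of $\mathcal A$ gives $A_0\in\mathcal A$ with $D+A_0$ in the interior of $\mathcal V$. Since $R\cdot R'>0$, there is also $A_1\in\mathcal A$ arbitrarily close to a multiple of $R'$. For it $(D+A_1)\cdot R'<0$, so $D+A_1\notin\mathcal V$. Hence for some $A\in\mathcal A$ the class $D+A$ is on the boundary of $\mathcal V$.

Thus $D+A\equiv E$, where $E$ is effective, invariant and vertical. Its support contains no whole fiber, because $R$ is interior. So the intersection form is negative definite on this support.

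Run the equivariant $(D+A)$-minimal model program over $\PP^1$. It ends with a surface $S$ on which the image of $E$ is relatively nef, hence zero. The image of $A$ remains ample at each step. Therefore every step is $D$-negative and does not decrease the discrepancies of $(Z,c\Delta)$. Also $-(K_S+c\Delta)$ is numerically equivalent to the image of $A$, so it is ample.

By \cite{Al} the surfaces $S$ are bounded. So are the curves $\Delta$, since $-K_S-c\Delta$ is ample. A fixed multiple of $-(K_S+c\Delta)$ therefore gives an equivariant embedding of bounded degree. The degree of $R$ is bounded because $-(K_S+c\Delta)\cdot R\le2$.
\end{proof}

\begin{corollary}\label{classB}
An involution of class \type{B} has a conic structure whose $G$-pair $(S,\Delta)$ belongs to a fixed bounded family. The number of conic structures with a given such pair is bounded.
\end{corollary}

\begin{proof}
Apply Lemma \ref{two} with $c=1/3$. Remove from $S$ its singular points and $\Delta$. In case $(-)$ remove the fixed locus as well, and divide by $\iota$. The resulting smooth surfaces $S^\circ$ are bounded. By purity, $d$ comes from $H^1(S^\circ,\mu_2)$ and $\alpha$ comes from $H^2(S^\circ,\mu_2)$. These groups have bounded order. Now use Lemma \ref{invariants}.
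\end{proof}

\section{Links: the proof of the classification}\label{s4}

\begin{lemma}\label{curve}
Let $\chi$ be a link from $X/Z$ to $X'/Z'$ over a curve $T$, with $\dim Z=2$. Then the fibers $R$ of $Z\to T$ form a pencil of rational curves with $\delta(R)\le7$. If $\delta(R)\ge6$, then $\dim Z'=2$ and the conic structures $X/Z$ and $X'/Z'$ are $G$-isomorphic.
\end{lemma}

\begin{proof}
We have $U_0=X$. The generic fibers of the $U_i\to T$ are smooth projective surfaces that are isomorphic in codimension one. So they are one and the same surface $V$. The classes $H,H'$ are nef on $V$, and the cone which they span contains a class ample on $V$. As $-K$ is interior to this cone, $V$ is a del Pezzo surface.

The class $H$ defines a conic bundle on $V$. Its base has genus zero, and Lemma \ref{smooth} gives $\delta(R)\le8-K_V^2\le7$.

The restriction map $N^1(X/T)^G\to N^1(V)^G$ is surjective, and its target has dimension at least two. So it is bijective. The class $H'$ is not ample on $V$. Otherwise it would contract a vertical divisor of $U_r$, whose class would be a non-zero element of the kernel. Hence $H$ and $H'$ span the invariant nef cone of $V$.

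If $\delta(R)\ge6$, then $K_V^2\le2$. Let $\beta$ be the Bertini or Geiser involution of $V$. It is canonically defined, so it commutes with $G$, even when $G$ acts non-trivially on $T$. It acts as $-1$ on $K_V^\perp$, and therefore interchanges the rays of $H$ and $H'$. So $H'$ defines a conic bundle, $U_r=X'$, and $\chi\circ\beta$ identifies the two conic structures.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}(i), (ii)}]
Let $X/Z$ be a $G$-Mori fiber space which is $G$-birational to $Y$. Since $\tau$ is not of class \type{F}, we have $\dim Z>0$. Define a $G$-stable subfield $L(X/Z)\subset\CC(X)$ as follows. If $Z$ is a surface with a small pencil, then this pencil is unique, because $\tau$ is not of class \type{B}, and we let $L(X/Z)$ be the field of the pencil. In all other cases let $L(X/Z)=\CC(Z)$.

We claim that the extension $\CC(X)\supset L(X/Z)$ does not depend on $X/Z$, up to $G$-isomorphism. It suffices to consider one link, over a variety $T$.

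By \ref{links}, $T$ is not a point. If $T$ is a surface, then the link preserves the conic structure, and hence the field $L$. Let $T$ be a curve. If one end of the link has a two-dimensional base and $\delta(R)\ge6$, then the two conic structures are isomorphic by Lemma \ref{curve}, and an isomorphism between them preserves $L$. Otherwise $L=\CC(T)$ at both ends. This proves the claim.

The field $L$ is rational, of transcendence degree $2$ or $1$, and $G$ acts on it trivially or faithfully. These four possibilities give the four normal forms. For \type{D^-} we choose $t$ so that $\tau(t)=-t$, and use Galois descent.

Conversely, take any normal form of $\tau$ and run the equivariant minimal model program over a model of its base. When the normal form comes with a conic structure, run it over the base of that structure. The result is a $G$-Mori fiber space whose field $L$ is the given field $\CC(u,v)$ or $\CC(t)$. So the type is unique, and two normal forms are conjugate if and only if the corresponding extensions are $G$-isomorphic.

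In types \type{C^\pm} we conclude by Lemma \ref{invariants}. In types \type{D^\pm} it remains to note that the automorphisms of $\CC(t)$ commuting with $t\mapsto-t$ are the maps $t\mapsto\lambda t^{\pm1}$.
\end{proof}

The next statement is an equivariant form of Sarkisov's criterion \cite{Sa}.

\begin{proposition}\label{4K}
Suppose that $\tau$ has a conic structure such that $4K_S+\Delta$ is pseudo-effective on every smooth $G$-model $S$. Then $\tau$ is non-exceptional, of type \type{C^\pm}.
\end{proposition}

\begin{proof}
Every invariant pencil of rational curves has $\delta(R)\ge8$. Let $\pi\colon X\to Z$ be a $G$-Mori fiber space with this conic structure, and let $\Delta_X\supset\Delta$ be its degeneracy curve. For a general very ample curve $A\subset Z$, adjunction on the surface $\pi^{-1}(A)$ gives
\[
K_X^2\cdot\pi^*A=-(4K_Z+\Delta_X)\cdot A\le0.
\]
Hence no multiple of $-K_X$ is both big and mobile.

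By \ref{links} and Lemma \ref{curve}, every link from $X/Z$ is therefore over a surface. So all $G$-Mori models have the given conic structure. This excludes class \type{B}. It also excludes class \type{F}, because the equivariant minimal model program, run on a terminalization of a canonical Fano threefold, keeps a multiple of $-K$ big and mobile.
\end{proof}

\begin{example}
Let $\phi(u,v)$ be even in $u$ and define a smooth projective curve $\Gamma$ of degree at least $12$. The Cremona involution
\[
(u,v,x)\longmapsto\bigl(-u,\,v,\,\phi(u,v)/x\bigr)
\]
has a conic structure of kind $(-)$ with $\alpha=(u^2,\phi)$, and $\Gamma\subset\Delta$. The pair $(\PP^2,\frac14\Gamma)$ is terminal, so Proposition \ref{4K} applies. Thus the involution is of type \type{C^-}. It has $\F(\tau)=\varnothing$ by \cite[Remark 3.3]{P}.
\end{example}

\section{Del Pezzo fibrations}\label{s5}

In this section $G$ is trivial. For a surface $V$ over $\CC(t)$, we say that its \emph{total space is rational} if the function field of $V$ is purely transcendental over $\CC$.

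\begin{proposition}\label{rigid}
The del Pezzo surfaces $V$ over $\CC(t)$ with $\Pic(V)\simeq\ZZ$, $K_V^2\le3$ and rational total space form a bounded set.
\end{proposition}

\begin{proof}
Take a Mori fiber space over $\PP^1$ with generic fiber $V$, and decompose a birational map to $\PP^3$ into links. By \ref{surfaces}, links over $\PP^1$ lead to del Pezzo fibrations with generic fiber isomorphic to $V$. So we reach such a fibration $X/\PP^1$ from which a link over a point starts. Here $U_0=X$. Let $W$ be the Fano threefold given by \ref{links}. These threefolds are bounded \cite{KMMT}.

Let $p$ and $q$ be the maps from a common resolution to $X$ and $W$. The negativity lemma gives $q^*(-K_W)\le p^*(-K_X)$. Restrict this inequality to a general fiber and compare volumes. We find that the members of the induced pencil on $W$ have anticanonical degree at most $K_V^2$.

So the threefolds $W$ with their pencils are bounded. We can therefore choose resolutions $\tilde W\to W$ on which the pencil is a morphism, in such a way that they are bounded together with their exceptional divisors.

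Each prime divisor of $X$ is either a divisor on $W$ or crepant over $W$. So it appears on $\tilde W$. The remaining divisors of $\tilde W$ are exceptional over $W$. Thus $V$ is obtained from the generic fiber of $\tilde W\to\PP^1$ by contracting some components of the exceptional divisor. These surfaces form a bounded set.
\end{proof}

\begin{proposition}\label{cb}
The conic bundles over $\PP^1_{\CC(t)}$ with rational total space and $4\le\delta(R)\le7$, where $|R|$ is the pencil defined by $t$, are bounded up to birational equivalence over $\CC(t)$.
\end{proposition}

\begin{proof}
Theorem \ref{CKPZ} gives a pencil $|R'|\ne|R|$ with $\delta(R')\le5$. In case (b) we take the lines through a general point. By Lemma \ref{two} with $c=1/4$, we may assume that $(S,\Delta,|R|)$ is in a bounded family. The class $\alpha$ comes from $H^2(S^\circ,\mu_2)$, where $S^\circ$ is the smooth locus of $S\setminus\Delta$.

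Over a geometric generic point of the parameter space this group is finite. Each of its elements becomes a quaternion symbol over the function field \cite{dJ}. Make a finite base change and shrink the parameter space. Then the groups $H^2(S^\circ,\mu_2)$ are constant, and these symbols represent all their elements on every fiber. This gives finitely many families of conics, and we finish by Noetherian induction.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}(iii)}]
For types \type{C^\pm} this is Theorem \ref{CKPZ}.

Let $\mathfrak W$ consist of the surfaces of Proposition \ref{rigid} and of a bounded set of representatives for those of Proposition \ref{cb}. All of them have rational total space, which gives one implication.

Conversely, suppose that $Y$ is rational and $V$ is not. Forgetting the $G$-action does not enlarge the discriminant of a conic structure. So $V$ is a del Pezzo surface, or is birational to a conic bundle with $\delta(R)\le5$. Pass to a minimal model and apply \ref{surfaces}. We find that $V$ is birational either to a del Pezzo surface with $\Pic\simeq\ZZ$ and degree at most $3$, or to a conic bundle with $4\le\delta(R)\le7$. Hence $V$ is birational to a member of $\mathfrak W$.
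\end{proof}

\section{The fixed surface: the proof of the Torelli theorem}\label{s6}

\begin{case}{\bf The constant $N$.}\label{N}
The surface $\F(\tau)$ appears as a divisor on every canonical model on which $G$ acts \cite[Proposition 3.4]{P}. So the surfaces $\F(\tau)$ for $\tau$ of class \type{F} are birationally bounded. The same holds for the surfaces fixed by the Bertini and Geiser involutions of the del Pezzo surfaces in Proposition \ref{rigid}.

Fix $N\ge72$ exceeding the canonical volumes of all these surfaces. From now on $F$ is a minimal surface of general type with $K_F^2>N$.
\end{case}

\begin{lemma}\label{pencil}
The surface $F$ has at most one pencil of irreducible curves of geometric genus at most $4$.
\end{lemma}

\begin{proof}
A general member $C$ of such a pencil satisfies $K_F\cdot C\le6$, by adjunction on a resolution of the base points. If $C'$ belongs to a second pencil, then $(C+C')^2\ge2$. The Hodge index theorem gives $2K_F^2\le12^2$, contrary to $K_F^2>72$.
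\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{Torelli}(i), (ii)}]
Let $\F(\tau)$ be birational to $F$. By \ref{N}, $\tau$ is not of class \type{F}. The surface $\F(\tau)$ dominates the base of each $G$-Mori model, and $G$ acts trivially on that base \cite[Remark 3.3]{P}.

So every conic structure is of kind $(+)$, with $\CC(F)\simeq\CC(u,v)(\sqrt d)$. A small pencil would lift to a family of curves of genus at most one covering $F$, which is impossible. Hence $\tau$ is non-exceptional. It is of type \type{C^+}, or of type \type{D^+} with $V$ a del Pezzo surface.

(i) The class $\alpha$ is split by $\sqrt d$, since the conic acquires a fixed point there. Conversely, a class split by $\sqrt d$ has the form $(d,\phi_1)$, and it is obtained by taking $\phi_2=-d\phi_1$. Every birational selfmap of $F$ is an automorphism. The assertion now follows from Theorem \ref{main}(ii), (iii).

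(ii) The fixed curve $C\subset V$ has genus at least two. By \cite[Proposition 5.2]{P}, $\tau$ is the Geiser or Bertini involution of $V$, and $C$ has genus $3$ or $4$. By Lemma \ref{pencil}, the surface $F$ determines the subfield $\CC(t)$ and the curve $C$.

The canonical model of $C$ determines $V/\tau$, which is the plane or the quadric cone containing it. The smooth locus of this surface is geometrically simply connected. So any two possible surfaces $V$ are quadratic twists of each other.

Fix one of them. Let $M=K_V^\perp\subset\Pic(\bar V)\otimes\QQ$, a Galois representation of dimension $7$ or $8$. The involution acts on $M$ as $-1$. Hence the twist $V_\chi$ by a quadratic character $\chi$ has representation $M\otimes\chi$.

If $\chi$ does not occur in $M$, then $\Pic(V_\chi)\simeq\ZZ$. By Proposition \ref{rigid} and the choice of $N$, the total space of $V_\chi$ is then not rational. At most eight characters occur in $M$.
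\end{proof}

\begin{proposition}\label{split}
Let $B=\{f=0\}\subset\PP^2$ be a very general curve of even degree $b\ge20$. Let $\alpha\in\Br\CC(\PP^2)$ be a non-zero class split by $\sqrt f$. Then the conic bundle defined by $\alpha$ is not rational.
\end{proposition}

\begin{proof}
Take a standard model over a blowup $S\to\PP^2$, with discriminant $\Delta=\sum\Delta_i$. Let $H$ be the pullback of a line. Put $c_i=H\cdot\Delta_i$ and $c=\sum c_i$. Then $c>0$, because $\Br\PP^2=0$. Let $g_i$ be the genus of the normalization of $\Delta_i$, and let $n_i$ be the number of its points lying over the nodes of $\Delta$. We claim that
\begin{equation}\label{omega}
\deg\omega_\Delta|_{\Delta_i}=2g_i-2+n_i\ge6c_i.
\end{equation}

If $c_i=0$, then $\Delta_i$ is rational. Its non-trivial double cover has at least two branch points, so $n_i\ge2$. If $\Delta_i$ is the proper transform of $B$, then $2g_i-2=b(b-3)\ge6b$.

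In the remaining case the residue of $\alpha$ along $\Delta_i$ is non-trivial and is killed by $\sqrt f$. So it is the class of $f$. Hence the pullback of $B$ to the normalization of $\Delta_i$ has at most $n_i$ points of odd multiplicity, and at most $(bc_i+n_i)/2$ points in all. Theorem \ref{Chen} gives
\[
2g_i-2+n_i/2\ge(b/2-4)c_i\ge6c_i.
\]
This proves \eqref{omega}.

Since $S$ is rational, we obtain
\[
h^0(K_S+\Delta)=h^0(\omega_\Delta)\ge\tfrac12\deg\omega_\Delta+1\ge3c+1.
\]
Let $S'\to S$ resolve the base points of the mobile part of $|K_S+\Delta|$, and let $|M|$ be the resulting free system. Then $h^0(M)\ge3c+1$ and $H\cdot M\le c-3$.

If $|M|$ were composed with a pencil, we would have $h^0(M)\le H\cdot M+1$, which is too small. So a general $M$ is smooth and irreducible. If it were rational, we would have
\[
h^0(M)=M^2+2=-K_{S'}\cdot M\le3H\cdot M,
\]
again too small. Hence $h^0(K_{S'}+M)=g(M)>0$. Pushing forward to $S$ gives $|2K_S+\Delta|\ne\varnothing$, and Theorem \ref{CKPZ} applies.
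\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{Torelli}(iii)}]
The class $K_F$ is the pullback of $\mathcal O_{\PP^2}(b/2-3)$. So $K_F\cdot C\ge7$ for every curve $C$, and $F$ has no pencil of genus at most $4$. Thus there is no class of type \type{D^+}.

The canonical map of $F$ is the double cover of $\PP^2$ followed by a Veronese embedding, and $B$ has no non-trivial projective automorphisms. So the covering involution is the only involution of $F$. By (i) and Proposition \ref{split}, the only possible class is the one with $\alpha=0$. It is represented by $x\mapsto f(u,v)/x$.
\end{proof}

\begin{remark}\label{many}
The proof of (i) also classifies the involutions of type \type{C^+} with fixed surface $F$ on all rationally connected threefolds: one omits conditions (a) and (b). For the double plane above take $\alpha=(f,l/l')$, with $l$ and $l'$ general linear forms. This class ramifies along both lines. We obtain uncountably many non-conjugate involutions with the same fixed surface.
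\end{remark}

\begin{thebibliography}{KMMT}

\bibitem[Al]{Al} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994), 779--810.

\bibitem[BB]{BB} L. Bayle, A. Beauville, \emph{Birational involutions of $\PP^2$}, Asian J. Math. 4 (2000), 11--17.

\bibitem[BLZ]{BLZ} J. Blanc, S. Lamy, S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021), 211--318.

\bibitem[CKPZ]{CKPZ} L. F. Cavenaghi, L. Katzarkov, D. Pomerleano, Z. Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem[Ch]{Ch} X. Chen, \emph{On algebraic hyperbolicity of log varieties}, Commun. Contemp. Math. 6 (2004), 513--559.

\bibitem[Co]{Co} A. Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom. 4 (1995), 223--254.

\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013), 389--405.

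\bibitem[I87]{I87} V. A. Iskovskikh, \emph{On the rationality problem for conic bundles}, Duke Math. J. 54 (1987), 271--294.

\bibitem[I96]{I96} V. A. Iskovskikh, \emph{Factorization of birational mappings of rational surfaces from the point of view of Mori theory}, Russian Math. Surveys 51 (1996), 585--652.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004), 71--94.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KMMT]{KMMT} J. Koll\'ar, Y. Miyaoka, S. Mori, H. Takagi, \emph{Boundedness of canonical $\QQ$-Fano 3-folds}, Proc. Japan Acad. Ser. A 76 (2000), 73--77.

\bibitem[KT]{KT} A. Kresch, Yu. Tschinkel, \emph{Invariants in equivariant birational geometry}, arXiv:2602.23998.

\bibitem[P13]{P} Yu. Prokhorov, \emph{On birational involutions of $\PP^3$}, Izv. Math. 77 (2013), 627--648; arXiv:1206.4985.

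\bibitem[P18]{P18} Yu. Prokhorov, \emph{The rationality problem for conic bundles}, Russian Math. Surveys 73 (2018), 375--456.

\bibitem[P21]{P21} Yu. Prokhorov, \emph{Equivariant minimal model program}, Russian Math. Surveys 76 (2021), 461--542.

\bibitem[Sa]{Sa} V. G. Sarkisov, \emph{On conic bundle structures}, Math. USSR-Izv. 20 (1983), 355--390.

\end{thebibliography}

\end{document}
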